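\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\rem}{\mathrm{rem}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Nonuniqueness by alternating dipole encounters]{Nonuniqueness of $2$D Euler Evolutions with $L^1\cap L^p$ Vorticity\\ by Alternating Dipole Encounters}
\author{Claude}
\date{Autonomous unpublished manuscript}

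\begin{abstract}
We give a short proof that the unforced two-dimensional Euler equation has two different Lagrangian evolutions from one compactly supported vorticity that lies in $L^p$ for every finite $p$. The datum is an explicit sequence of vortex dipoles, each aimed to pass close to the next larger one. A close passage turns the larger dipole by a small explicit angle, and a turned dipole misses its own target. In a finite truncation, hits and misses therefore alternate, starting from the smallest dipole, and the parity of the cutoff decides whether the largest dipole is turned. The even and the odd truncations converge, along subsequences, to different solutions. The argument needs no unstable configuration, no selection of initial parameters, and no estimate for the difference of two solutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

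We consider the planar incompressible Euler equation without force, in the vorticity form
\begin{equation}\label{eq:euler}
 \partial_t\omega+\Div(u\omega)=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{|x|^2}.
\end{equation}
With this normalization $\operatorname{curl}u=2\pi\omega$. The corresponding momentum equation is
\begin{equation}\label{eq:momentum}
 \partial_tu+\Div(u\otimes u)+\nabla\Pi=0,\qquad\Div u=0.
\end{equation}
By Yudovich's theorem \cite{Y63} (see also \cite[Ch.~8]{MB}), a bounded compactly supported vorticity has a unique global bounded evolution. Its velocity is continuous, is log-Lipschitz in space, and solves \eqref{eq:momentum}. The vorticity is transported by a flow of area-preserving homeomorphisms.

Whether uniqueness survives for vorticity in $L^1\cap L^p$ was open until October 2026. It was then answered negatively by Choi \cite{Choi}, by Coiculescu \cite{CoI,CoII}, by Hou, Qin, Song and Zhang \cite{HQSZ,HQSZ2}, and in the manuscript \cite{Hex}. Each of these works follows an exponential instability through infinitely many scales. The purpose of this paper is to prove the theorem by a more elementary mechanism, in which all vortices move almost along straight lines.

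\subsection{Statement of the result}

We use the solution class of \cite{HQSZ}.

\begin{definition}\label{def:class}
Let $1<p<\infty$. A triple $(\omega,u,\Phi)$ is a \emph{Lagrangian Euler evolution} on $[0,1]$ if the following hold.
\begin{enumerate}
\item $\omega\in C([0,1];L^1\cap L^p)$ is real, and $u=K*\omega$ solves \eqref{eq:momentum} in distributions for some pressure.
\item $\Phi$ is a regular Lagrangian flow of $u$. Thus $\Phi_t(x)=x+\int_0^tu(t',\Phi_{t'}(x))\dd t'$ for almost every $x$ and all $t$. Each $\Phi_t$ preserves measure and is invertible almost everywhere.
\item For every $t$, one has $\omega(t,\Phi_t(x))=\omega(0,x)$ for almost every $x$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
There are a real, compactly supported $\omega_0\in\bigcap_{1\le p<\infty}L^p(\R^2)$ and two triples $(\omega^j,u^j,\Phi^j)$, $j\in\{\mathrm{even},\mathrm{odd}\}$, which are Lagrangian Euler evolutions on $[0,1]$ for every $1<p<\infty$ and satisfy
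\[
 \omega^j(0)=\omega_0,\qquad u^j(0)=K*\omega_0,\qquad
 u^j\in C([0,1];L^\infty)\subset C([0,1];L^2_{\rm loc}).
\]
Both are renormalized solutions of \eqref{eq:euler}, and both conserve every initially finite vorticity norm and every absolutely integrable Casimir. There are $t_*\in(0,1]$, a real $\varphi_*\in C_c^\infty(\R^2)$ and $\gamma_*>0$ with
\begin{equation}\label{eq:gap}
 \int\varphi_*(x)\bigl(\omega^{\rm odd}(t_*,x)-\omega^{\rm even}(t_*,x)\bigr)\dd x\ge\gamma_*.
\end{equation}
\end{theorem}

This contains the main theorem of \cite{HQSZ}, where the datum may depend on $p$. That one datum can serve for all $p$ was shown in \cite{Choi,CoII,HQSZ2}. What is new here is the proof.

\subsection{Dynamical generation of the two evolutions}

\paragraph{\textbf{The initial array.}}
For every large $n$ we place a dipole, made of two tiny disks of opposite vorticity, with half-width $d_n$ and speed $v_n=(n!)^{-3}$. Larger dipoles are faster. If all dipoles moved freely, dipole $n$ would pass dipole $n+1$ at time $t_n=2^{-n}$, at a distance of about $nd_n$. We call such a passage a \emph{hit} on dipole $n$. Between its passage of dipole $n+1$ and its passage of dipole $n-1$, dipole $n$ travels $n^{20}$ times its own half-width.

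\smallskip
\paragraph{\textbf{A hit causes a miss, and a miss causes a hit.}}
A passing dipole shears the surrounding fluid, so it changes the impulse of a small dipole lying there. Total impulse is conserved, and the large dipole turns. The long flight that follows converts this small angle into a large displacement. The two possible outcomes are as follows.
\[
\begin{array}{c|c|c|c}
 \text{dipole }n+1&\text{distance at time }t_n&\text{dipole $n$ turns by}&\text{its offset at time }t_{n-1}\\ \hline
 \text{on course}&\asymp n\,d_n&\asymp n^{-13}&\asymp n^4d_{n-1}\\
 \text{turned}&\asymp n^4d_n&O(n^{-17})&O(d_{n-1})
\end{array}
\]
In the first row dipole $n$ goes on to miss dipole $n-1$. In the second row its offset is small compared with the planned distance $(n-1)d_{n-1}$, and it hits.

\smallskip
\paragraph{\textbf{The parity of the cutoff.}}
Keep only the dipoles with $n\le N$. Nothing turns dipole $N$, so it hits dipole $N-1$. That dipole misses dipole $N-2$, which then hits dipole $N-3$, and so on. Hence dipole $n$ is hit exactly when $N-n$ is odd. The truncated data converge to $\omega_0$ in every finite $L^p$, but the course of each fixed dipole depends on the parity of $N$.

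\subsection{Relation to the earlier constructions}

The closest works are \cite{Choi} and \cite{HQSZ}. From them we take the general plan of a cascade of concentrated patches that runs from small to large scales in finite time. Both place an unstable rotating quadrupole at each scale. They find a reference solution by a topological shooting argument, and they tune a phase at each scale. They also compare the patch boundaries of two solutions, because the transmitted signal can be smaller than the error of the point-vortex approximation.

The paper \cite{HQSZ2} uses stationary two-layer vortices, a nonlinear unstable orbit of analytic contours, and a transform of its quadrupole moment. The papers \cite{CoI,CoII} use concentric unstable rings whose spectrum is verified by interval arithmetic. According to the account in \cite{HQSZ}, the manuscript \cite{Hex} also rests on concentric unstable profiles.

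None of these steps is needed here. Free flight does the amplification, and each truncated solution is studied on its own. The signal is a power of $n$, while the relative size of a patch is exponentially small in $n$, so a crude bound on the supports is enough. The earlier works give information that ours does not. In \cite{CoII,HQSZ2} one of the solutions is stationary, and \cite{Choi,HQSZ2} obtain much slower growth of $\|\omega_0\|_p$ as $p\to\infty$.

\subsection{Literature review}

\paragraph{\textbf{Other forms of nonuniqueness.}}
Vishik \cite{Vishik} proved nonuniqueness in $L^1\cap L^p$ in the presence of a force. Without force, Bru\`e, Colombo and Kumar \cite{BCK} reached some $p>1$ by convex integration, and Grotto and Pappalettera \cite{GP} treated point vortices.

\smallskip
\paragraph{\textbf{Concentrated vortices.}}
Confinement of small patches goes back to Marchioro and Pulvirenti \cite{MP}. Symmetrized moment estimates of the kind used below appear in \cite{ISG}, and Meyer \cite{Meyer} proves long-time confinement of nearly circular vortices. Our Lemma~\ref{lem:patch} is a weaker and shorter version of the concentration lemma in \cite[Sec.~3]{HQSZ}. Its proof follows the same three steps: rearrangement, a high moment of an adapted radius, and a bound for outlying particles. The moving origin in Section~\ref{sec:geometry}, the exact cancellation in \eqref{eq:centroids}, and the symmetrization in Proposition~\ref{prop:patch} also come from that paper.

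\smallskip
\paragraph{\textbf{Drift and infinite chains of collisions.}}
The shear computed in Section~\ref{sec:model} is the transverse derivative of the drift found by Darwin \cite{Darwin}. Infinite chains of collisions are a known source of nonuniqueness in particle mechanics; see Lanford \cite{Lanford} and P\'erez Laraudogoitia \cite{PL}. The alternation of hits and misses is in the spirit of Thomson's lamp \cite{Thomson}.

\subsection{Analytical ingredients and organization of the proof}

Section~\ref{sec:model} computes the effect of one hit. Section~\ref{sec:scales} defines the datum and states the patch estimate, whose proof is postponed to Section~\ref{sec:patch}. Sections~\ref{sec:geometry} and~\ref{sec:deflection} improve four bootstrap bounds on a common time interval, and Section~\ref{sec:completion} passes to the limit. Apart from textbook estimates for $K$, we quote only Yudovich's theorem, the Riesz rearrangement inequality, and the linear transport theory of DiPerna and Lions.

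\subsection*{Conventions}
We identify $\R^2$ with $\mathbb C$, so that $K(x)=\ii/\bar x$. Balls $B(x,r)$ are closed. All dipole indices are at least $n_0$, a large integer that is fixed at the end. The constants in $O(\cdot)$, $\lesssim$ and $\asymp$ are absolute. The symbol $o(1)$ stands for a real or complex quantity that tends to zero as $n_0\to\infty$, uniformly in the indices, the cutoff and the time. A prime denotes $\mathrm d/\mathrm dt$, and a dot denotes the derivative in a rescaled time $s$.

\section{The isolated two-dipole model}\label{sec:model}

Point vortices of strengths $\pm2$ at $\pm\ii$ travel with velocity $1$. They generate the field
\begin{equation}\label{eq:g}
 2K(z-\ii)-2K(z+\ii)=\overline{g(z)},\qquad g(z)=\frac4{z^2+1}.
\end{equation}
Seen from this pair, a much smaller and slower dipole at $z$ moves with velocity close to $-1+\overline{g(z)}$. The vector $\zeta$ joining its two vortices obeys the linearized equation. The net change of $\zeta$ vanishes to first order in $g$, and the next lemma gives the second-order term. We write $g_z$ for the complex derivative.

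\begin{lemma}[Shear in one passage]\label{lem:shear}
Let $\zeta_0=\ii e^{\ii\pi/4}$. Let $z,\zeta$ be Lipschitz functions on an interval $[s_-,s_+]\supset[-n^3,n^3]$ such that
\begin{gather*}
 z=(1+o(1))(\ii n-s),\qquad \dot z=-1+\overline{g(z)}+O(n^{-3}),\\
 \zeta=\zeta_0+O(n^{-2}),\qquad
 \int_{s_-}^{s_+}\bigl|\dot\zeta-\overline{g_z(z)\zeta}\bigr|\dd s=O(n^{-5}).
\end{gather*}
Then $\zeta(s_+)-\zeta(s_-)=-(12\sqrt2\,\pi+o(1))\,n^{-4}$.
\end{lemma}

\begin{proof}
Put $G(s)=g(z(s))$, so that $G=O(n^{-2})$ and $\int(|\dot G|+|z|^{-3})\dd s=O(n^{-2})$. Write $\equiv$ for equality up to a function with $L^1$ norm $O(n^{-5})$. Since $1/\dot z=-1-\bar G+O(n^{-3})$, we have $g_z(z)=\dot G/\dot z\equiv-\dot G(1+\bar G)$. Hence $\dot\zeta\equiv-\dot{\bar G}(1+G)\bar\zeta$, and
\[
 \frac{\mathrm d}{\mathrm ds}\bigl(\zeta+\bar G\bar\zeta\bigr)
 \equiv-G\dot{\bar G}\bar\zeta-\bar G\dot G(1+\bar G)\zeta
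 \equiv-2\Re\bigl(\bar G\dot G\zeta_0\bigr).
\]
Moreover $\bar G\dot G=(32+o(1))\,\bar z|z|^{-6}$, so
\[
 \int_{s_-}^{s_+}\bar G\dot G\dd s
 =32\int_\R\frac{-\ii n-s}{(n^2+s^2)^3}\dd s+o(n^{-4})
 =-(12\pi\ii+o(1))\,n^{-4}.
\]
Finally $G(s_\pm)=O(n^{-6})$ and $24\pi\Re(\ii\zeta_0)=-12\sqrt2\,\pi$.
\end{proof}

\section{The multiscale construction and one technical estimate}\label{sec:scales}

\subsection{Scales and free trajectories}

The encounter time, speed, direction, velocity and half-width of dipole $n$ are
\[
 t_n=2^{-n},\qquad v_n=(n!)^{-3},\qquad e_n=e^{\ii n\pi/4},\qquad
 W_n=v_ne_n,\qquad d_n=n^{-20}v_nt_n.
\]
Its circulation, impulse scale, initial patch radius and allowed patch radius are
\[
 \Gamma_n=2v_nd_n,\qquad P_n=\Gamma_nd_n,\qquad
 a_n=(3^{-11n}\Gamma_n)^{1/2},\qquad r_n=3^{4n}a_n.
\]
Then $v_n/d_n=n^{20}2^n$ and
\begin{equation}\label{eq:ratios}
 \frac{v_{n+1}}{v_n}=\frac1{(n+1)^3},\qquad
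 \frac{d_{n+1}}{d_n}=\frac{1+o(1)}{2n^3},\qquad
 \frac{P_{n+1}}{P_n}=\frac{1+o(1)}{4n^9},\qquad r_n\le3^{-n}d_n.
\end{equation}
The free trajectory of dipole $n$ is
\[
 Y_n(t)=p_n+W_n(t-t_n),\qquad
 p_n=\sum_{m\ge n}(W_{m+1}t_{m+1}-\ii me_md_m)=(1+o(1))W_{n+1}t_{n+1}.
\]
The points $p_n$ are chosen so that
\begin{equation}\label{eq:aim}
 Y_{n+1}(t)-Y_n(t)=\ii ne_nd_n+(W_{n+1}-W_n)(t-t_n).
\end{equation}
Dipoles $n$ and $n+1$ will meet during $J_n=[\frac34t_n,\frac32t_n)$. These intervals are disjoint, and $J_n$ begins where $J_{n+1}$ ends.

The angle between $p_n$ and $W_n$ is $\pi/4+o(1)$, so $|Y_n(t)|\asymp v_{n+1}t_n+v_n|t-t_n|$. With $\ell_n(t)=v_{n+1}(t+t_n)$, this gives, for $t\ge0$,
\begin{equation}\label{eq:Y}
 \ell_n\lesssim|Y_n|\lesssim v_n(t+t_n),\qquad
 |Y_n|\asymp v_n|t-t_n|\asymp v_n(t+t_n)\quad\text{if }t\notin J_n.
\end{equation}
Note also that $d_n=o(\ell_n)$.

\subsection{The datum}

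Let $\mu_n^\pm(0)$ be the uniform probability density on the disk of radius $a_n$ centered at $Y_n(0)\pm\ii e_nd_n$, and set
\begin{equation}\label{eq:datum}
 \omega_0=\sum_{n\ge n_0}\Gamma_n\bigl(\mu_n^+(0)-\mu_n^-(0)\bigr).
\end{equation}
Since $|Y_n(0)|=(1+o(1))v_nt_n$, the disks are disjoint and lie in a bounded set. On the two disks of index $n$ the datum equals $\pm3^{11n}/\pi$. Therefore
\[
 \|\omega_0\|_p^p=2\sum_{n\ge n_0}\Gamma_n(3^{11n}/\pi)^{p-1}<\infty\qquad(1\le p<\infty),
\]
because $\Gamma_n\le(n!)^{-6}$.

\subsection{The technical input}

A strain of size $\eps$ could stretch a passive disk exponentially on the time scale $\eps^{-1}$. The rotation of a vortex patch prevents this for a longer time.

\begin{lemma}[Confinement of a strained patch]\label{lem:patch}
There is $\eps_0>0$ with the following property. Let $0<\eps<\eps_0$, $R=\eps^{-2/5}$ and $0\le T\le\eps^{-11/10}$. Let $\mu(0)$ be the uniform probability density on a unit disk, and let $\mu$ be transported on $[0,T]$ by an area-preserving flow with continuous velocity $\pm K*\mu+V$. Let $b(t)$ be the centroid, and assume $\supp\mu(t)\subset B(b(t),R)$. Assume that near these balls $\Div V=0$ and $\nabla V$ is $C^1$ in $(t,x)$, and that on them
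\[
 |\nabla V|\le\eps,\qquad|(\partial_t+b'\cdot\nabla)\nabla V|\le\eps^2.
\]
Then $\supp\mu(t)\subset B(b(t),R/2)$ for $0\le t\le T$.
\end{lemma}

\section{Separation and patch bounds on a common time interval}\label{sec:geometry}

Fix a cutoff $N\ge n_0$. Let $\omega^N$ be the Yudovich solution whose datum consists of the terms $n\le N$ of \eqref{eq:datum}, and let $\mu_n^\pm(t)$ be the transported densities. In this section and the next, indices lie in $[n_0,N]$ and positions are measured from the fluid particle that starts at the origin. In these coordinates the transporting velocity is
\[
 \sum_m\bigl(U_m(t,x)-U_m(t,0)\bigr),\qquad U_m=\Gamma_mK*(\mu_m^+-\mu_m^-).
\]
Write the centroids of $\mu_n^\pm$ as
\[
 b_n^\pm=X_n\pm\ii e_nd_n(1+w_n),\qquad X_n(0)=Y_n(0),\quad w_n(0)=0.
\]
Thus $X_n$ is the midpoint of dipole $n$, and the complex number $w_n$ records its change of width and direction. We say that $n$ is \emph{hit} if $N-n$ is odd. For $n<N$, the rescaled time, the relative position and its predicted value at time $t_n$ are
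\[
 s_n=\frac{v_n(t-t_n)}{d_n},\qquad z_n=\frac{X_{n+1}-X_n}{e_nd_n},\qquad
 \beta_n=\begin{cases}\ii n&\text{if $n$ is hit},\\ \frac{3\pi}2(1-\ii)n^4&\text{otherwise}.\end{cases}
\]
For real $s$ we have $|\beta_n-s|\ge n$ and $|\beta_n-s|\asymp|\beta_n|+|s|$.

\begin{definition}[Bootstrap regime]\label{def:bootstrap}
The regime holds on $[0,T]$, $T\le1$, if throughout this interval and for all $n$,
\begin{align}
 &\supp\mu_n^\pm\subset B(b_n^\pm,r_n),\tag{B1}\label{B1}\\
 &|w_n|\le\tfrac12,\tag{B2}\label{B2}\\
 &|X_n-Y_n|\le\tfrac12|Y_n|,\tag{B3}\label{B3}\\
 &|z_n-(\beta_n-s_n)|\le\tfrac12|\beta_n-s_n|\qquad(n<N).\tag{B4}\label{B4}
\end{align}
\end{definition}

All four bounds are strict at $t=0$. For \eqref{B4} this follows from \eqref{eq:aim} and $s_n(0)=-n^{20}$. In Sections~\ref{sec:geometry} and~\ref{sec:deflection} we assume the regime on $[0,T]$ and consider only times $t\le T$.

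\subsection{Remote fields and the dipole equations}

Dipole $m$ is neutral and is supported in $B_m=B(X_m,2d_m)$. Hence
\begin{equation}\label{eq:far}
 |\nabla^kU_m(x)|\lesssim P_m|x-X_m|^{-2-k}\qquad(|x-X_m|\ge4d_m,\ k=0,1).
\end{equation}
For $n<N$, call $n$ and $n+1$ \emph{partners} during $J_n$. At each time an index has at most one partner. The velocity acting on dipole $n$, apart from $U_n$, is
\[
 V_n(x)=\sum_{m\ne n}U_m(x)-\sum_mU_m(0).
\]
Let $V_n^\rem$ be $V_n$ with the term $U_m(x)$ of the current partner $m$ removed, if there is one.

\begin{lemma}[Remote fields]\label{lem:remote}
On $B_n$,
\[
 |\nabla V_n^\rem|+\frac{|V_n^\rem|}{v_n(t+t_n)}\lesssim S_n(t):=\sum_{m=n_0}^n\frac{P_m}{\ell_m^3}.
\]
Moreover $S_n\lesssim n^{-31}/t_n$, $(t+t_n)S_n=o(1)$, and $\int_0^1S_n\dd t=o(1)$.
\end{lemma}

\begin{proof}
The last three bounds follow from $P_m\ell_m^{-3}\asymp m^{-31}t_m^2(t+t_m)^{-3}$.

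Suppose that $m<n$ and that $m,n$ are not partners. Then either $n\ge m+2$ or $t\notin J_m$. In both cases \eqref{eq:Y} gives $v_n(t+t_n)=o(|Y_m|)$. By \eqref{B3},
\begin{equation}\label{eq:separation}
 \text{the convex hull of $\{0\}\cup B_n$ lies at distance $\gtrsim\ell_m$ from $B_m$.}
\end{equation}
On $B_n$, therefore, $|\nabla U_m|\lesssim P_m\ell_m^{-3}$ and $|U_m(x)-U_m(0)|\lesssim P_m\ell_m^{-3}v_n(t+t_n)$.

Now exchange the two indices in \eqref{eq:separation}. The indices $m>n$ other than the partner produce on $B_n$ a total gradient $O(P_n\ell_n^{-3})$ and a total velocity $O(P_n\ell_n^{-2})$.

There remain the constants $U_m(0)$ with $m\ge n$, and $U_{n-1}(0)$ if $n-1$ is the partner. By \eqref{B3} and \eqref{eq:far},
\[
 |U_m(0)|\lesssim P_m\ell_m^{-2}\asymp m^{-34}v_m\,t_m^2(t+t_m)^{-2},
\]
and the sum over $m\ge n$ is $O(P_n\ell_n^{-2})$. Since $\ell_n\le\ell_{n-1}\le2v_n(t+t_n)$, all these velocities are $O(v_n(t+t_n)S_n)$.
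\end{proof}

Because $K$ is odd, a patch does not move its own centroid, and the two patches of a dipole give each other the same mean velocity. Thus
\begin{equation}\label{eq:centroids}
 (b_n^\pm)'=M_n+\int V_n\dd\mu_n^\pm,\qquad
 M_n=-\Gamma_n\iint K(x-y)\dd\mu_n^+(x)\dd\mu_n^-(y).
\end{equation}
By \eqref{B1}, \eqref{B2} and \eqref{eq:ratios}, $M_n=W_n/(1+\bar w_n)+O(3^{-n}v_n)$. The term $M_n$ cancels in $w_n'$, so $|w_n'|\lesssim\sup_{B_n}|\nabla V_n|$.

To record the field of a partner, put
\[
 \sigma_n(t)=\frac{\ind_{J_n}(t)}{|\beta_n|+|s_n(t)|}\quad(n_0\le n<N),\qquad\sigma_{n_0-1}=\sigma_N=0.
\]
By \eqref{B4}, the balls $B_n$ and $B_{n+1}$ are at distance $\gtrsim d_n/\sigma_n$ during $J_n$. Combining \eqref{eq:far}, \eqref{eq:centroids} and Lemma~\ref{lem:remote} gives the \emph{dipole equations}
\begin{align}
 |w_n'|&\lesssim S_n+n^{-9}\frac{v_n}{d_n}\sigma_n^3+\frac{v_{n-1}}{d_{n-1}}\sigma_{n-1}^3,\label{eq:w}\\
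 \Bigl|X_n'-\frac{W_n}{1+\bar w_n}\Bigr|&\lesssim
 3^{-n}v_n+v_n(t+t_n)S_n+n^{-9}v_n\sigma_n^2+v_{n-1}\sigma_{n-1}^2.\label{eq:X}
\end{align}
We integrate them with the help of
\begin{equation}\label{eq:sigma}
 \sigma_n\le\frac1n,\qquad\int\frac{v_n}{d_n}\sigma_n^k\dd t\lesssim|\beta_n|^{1-k}\quad(k=2,3).
\end{equation}

\subsection{Spatial confinement}

\begin{proposition}[Nearly free motion]\label{prop:free}
We have $w_n=o(1)$ and $X_n-Y_n=o(|Y_n|)$, which improves \eqref{B2} and \eqref{B3}. More precisely, $|w_n|\lesssim n^{-2}$ for $t\le3t_n$, and
\begin{equation}\label{eq:wsmall}
 |w_n|\lesssim\begin{cases}n^{-11}&\text{if $n$ is hit},\\ n^{-17}&\text{otherwise},\end{cases}
 \qquad\text{for }t\le\tfrac32t_n.
\end{equation}
For $n<N$, the bound \eqref{B4} is strict outside $J_n$, and $\mathrm dz_n/\mathrm ds_n=-1+O(n^{-2})$ in $J_n$.
\end{proposition}

\begin{proof}
Integrate \eqref{eq:w}. The first term contributes $O(n^{-31})$ up to time $3t_n$, and $o(1)$ in all. The second contributes $O(n^{-9}|\beta_n|^{-2})$, and nothing if $n=N$. The third vanishes before time $\frac32t_n$ and contributes $O(n^{-2})$. This proves the bounds on $w_n$.

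For $t<\frac32t_n$, equation \eqref{eq:X} now gives
\begin{equation}\label{eq:Xearly}
 X_n'=W_n+O(n^{-11}v_n).
\end{equation}
Hence $|X_n-Y_n|\lesssim n^{-11}v_nt_n=o(\ell_n)$ at these times. At later times \eqref{eq:X} gives $|X_n-Y_n|\le o(v_nt)+O(d_{n-1})=o(v_nt)$. By \eqref{eq:Y}, both bounds are $o(|Y_n|)$.

Outside $J_n$ it follows that $X_{n+1}-X_n=-(1+o(1))W_n(t-t_n)$, that is, $z_n=-(1+o(1))s_n$. There $|s_n|\ge n^{20}/4$, so $\beta_n=o(|s_n|)$ and \eqref{B4} is strict. Inside $J_n$ we use $\mathrm dz_n/\mathrm ds_n=(X_{n+1}'-X_n')/W_n$, together with \eqref{eq:Xearly} and $|X_{n+1}'|\lesssim v_{n+1}+n^{-2}v_n$.
\end{proof}

\subsection{Patch bounds}

\begin{proposition}[Concentration]\label{prop:patch}
We have $\supp\mu_n^\pm\subset B(b_n^\pm,r_n/2)$, which improves \eqref{B1}.
\end{proposition}

\begin{proof}
Let $\mu$ be a patch of index $n$ with centroid $b$. Let $V$ be the transporting velocity without the self-induced field of $\mu$. Let $\nu$ be any other patch, of index $m$, and put $l=\min(m,n)$. By \eqref{B2}, \eqref{B4} and \eqref{eq:separation}, the ball in \eqref{B1} that contains $\nu$ lies at distance $\gtrsim d_l$ from $B(b,r_n)$. On $B(b,r_n)$ we thus have
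\[
 |\nabla V|\lesssim\sum_m\Gamma_md_l^{-2}\lesssim\sum_{l\le n}\frac{v_l}{d_l}\lesssim n^{20}2^n.
\]
If $u$ denotes the transporting velocity, then
\[
 (\partial_t+b'\cdot\nabla)\nabla(K*\nu)(x)=\int\nabla^2K(x-y)\bigl(b'-u(y)\bigr)\dd\nu(y).
\]
On the support of $\nu$ we have $u=\pm\Gamma_mK*\nu+O(v_{m-1})$, by Lemma~\ref{lem:remote} and \eqref{eq:far}. Likewise $b'=O(v_{n-1})$. The terms other than the self-induced field therefore contribute $O(l^3v_ld_l^{-3})$. After exchanging $y$ and $y'$ in half of the integral, the self-induced field contributes
\[
 \mp\frac{\Gamma_m}2\iint\bigl(\nabla^2K(x-y)-\nabla^2K(x-y')\bigr)K(y-y')\dd\nu(y)\dd\nu(y')
 =O(\Gamma_md_l^{-4})=O(v_ld_l^{-3}).
\]
Multiplying by $\Gamma_m$ and summing, we obtain
\[
 |(\partial_t+b'\cdot\nabla)\nabla V|\lesssim\sum_{l\le n}l^3\Bigl(\frac{v_l}{d_l}\Bigr)^2\lesssim n^{43}4^n.
\]
For large $n_0$ the two quantities are at most $3^n$ and $9^n$. Measure lengths in units of $a_n$ and times in units of $a_n^2/\Gamma_n=3^{-11n}$. Then Lemma~\ref{lem:patch} applies with $\eps=3^{-10n}$, because $r_n/a_n=\eps^{-2/5}$ and $3^{11n}T\le\eps^{-11/10}$.
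\end{proof}

\section{Deflection forced by the adjacent smaller dipole}\label{sec:deflection}

It remains to improve \eqref{B4} inside $J_n$. If $T\ge\frac32t_n$, define the \emph{deflection} of dipole $n$ by
\[
 \kappa_n=w_n(\tfrac32t_n).
\]
We first show that $\kappa_{n+1}$ determines where dipoles $n$ and $n+1$ pass each other. We then compute the deflection caused by a hit.

\subsection{From a deflection to the next passage}

\begin{lemma}[Free flight]\label{lem:flight}
For $n<N$ and $t\in J_n$,
\begin{equation}\label{eq:flight}
 z_n=\ii n-s_n-\frac{e^{\ii\pi/4}n^{20}}{2(n+1)^3}\,\bar\kappa_{n+1}+O(1+n^{-2}|s_n|).
\end{equation}
In particular, if $n$ is hit, then $z_n=(1+o(1))(\ii n-s_n)$ in $J_n$.
\end{lemma}

\begin{proof}
Let $m$ be an index. Consider times $t\le t_m$, or, if $\kappa_m$ is defined, all times $t\le t_{m-1}$. Integrate \eqref{eq:w} from $0$ when $t\le t_m$, and from $\frac32t_m$ when $t>t_m$. In neither case does the interval of integration cross $t_m$ or $t_{m-1}$, so
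\[
 w_m=\kappa_m\ind_{\{t>t_m\}}+O\bigl(m^{-31}+m^{-9}\sigma_m^2+\sigma_{m-1}^2\bigr).
\]
Since $|\kappa_m|^2\lesssim m^{-22}$ by \eqref{eq:wsmall}, equation \eqref{eq:X} becomes
\[
 X_m'=W_m-W_m\bar\kappa_m\ind_{\{t>t_m\}}+O\bigl(m^{-22}v_m+v_m\sigma_m^2+v_{m-1}\sigma_{m-1}^2\bigr).
\]
The first two errors have integral $O(d_m)$. The third vanishes for $t\le t_m$ and has integral $O(d_{m-1})$.

Take $m=n$ and $m=n+1$. For $t\in J_n$ with $t\le t_n$, the number $\kappa_{n+1}$ is defined, and
\[
 X_n=Y_n+O(d_n),\qquad X_{n+1}=Y_{n+1}-W_{n+1}\bar\kappa_{n+1}(t-t_{n+1})+O(d_n).
\]
Subtract, use \eqref{eq:aim}, and note that
\[
 \frac{W_{n+1}(t-t_{n+1})}{e_nd_n}=\frac{e^{\ii\pi/4}}{(n+1)^3}\Bigl(s_n+\frac{n^{20}}2\Bigr).
\]
This proves \eqref{eq:flight} for $s_n\le0$. It extends to $s_n>0$ because $\mathrm dz_n/\mathrm ds_n=-1+O(n^{-2})$.

If $n$ is hit, then $n+1$ is not, and $|\kappa_{n+1}|\lesssim n^{-17}$ by \eqref{eq:wsmall}. The third term in \eqref{eq:flight} is then $O(1)$.
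\end{proof}

\subsection{The deflection caused by a hit}

\begin{proposition}[Recoil]\label{prop:recoil}
If $n$ is hit and $T\ge\frac32t_n$, then $\kappa_n=-(3\sqrt2\,\pi\ii+o(1))\,n^{-13}$.
\end{proposition}

\begin{proof}
During $J_n$, use the time $s=s_n\in[-n^{20}/4,n^{20}/2]$ and the position $z=(x-X_n)/(e_nd_n)$. By \eqref{B1} and \eqref{eq:wsmall}, the patches of dipole $n$ lie within $O(n^{-11})$ of $\pm\ii$. Thus \eqref{eq:g} gives, for $|z|\ge n/4$,
\begin{equation}\label{eq:model}
 \frac{U_n}{W_n}=\overline{g(z)}+E(z),\qquad|\nabla^kE|\lesssim n^{-11}|z|^{-2-k}\quad(k=0,1).
\end{equation}
Put $\delta=d_{n+1}/d_n=O(n^{-3})$ and
\[
 \zeta=\frac{b_{n+1}^+-b_{n+1}^-}{2e_nd_{n+1}}=\zeta_0(1+w_{n+1})=\zeta_0+O(n^{-2}).
\]
The patches of dipole $n+1$ lie within $3^{-n}\delta$ of $z_n\pm\delta\zeta$. Insert $V_{n+1}=U_n+V_{n+1}^\rem$ and \eqref{eq:model} into \eqref{eq:centroids}, and expand $g$ about $z_n$. Using $M_{n+1}=O(n^{-3}v_n)$, Lemma~\ref{lem:remote} and \eqref{eq:Xearly}, we get
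\begin{align*}
 \dot z_n&=-1+\overline{g(z_n)}+O(n^{-3}),\\
 \dot\zeta&=\frac1{2\delta W_n}\int V_{n+1}\dd(\mu_{n+1}^+-\mu_{n+1}^-)
 =\overline{g_z(z_n)\zeta}+O\Bigl(n^{-3}|z_n|^{-3}+\frac{d_n}{v_n}S_{n+1}\Bigr).
\end{align*}
The last error has integral $O(n^{-5})$ in $s$. Together with Lemma~\ref{lem:flight}, this verifies the hypotheses of Lemma~\ref{lem:shear}. Over $J_n$, therefore, $\zeta$ changes by $-(12\sqrt2\,\pi+o(1))n^{-4}$.

The joint impulse of the two dipoles is
\[
 \Gamma_n(b_n^+-b_n^-)+\Gamma_{n+1}(b_{n+1}^+-b_{n+1}^-)
 =2e_n\bigl(\ii P_n(1+w_n)+P_{n+1}\zeta\bigr).
\]
In its derivative the mutual interactions cancel exactly, because $K$ is odd. By Lemma~\ref{lem:remote}, the remote fields change it by $O(n^{-31}P_n)$ over $J_n$. Also $w_n(\frac34t_n)=O(n^{-31})$ by \eqref{eq:w}. Hence
\[
 \kappa_n=-\ii\,\frac{P_{n+1}}{P_n}\,(12\sqrt2\,\pi+o(1))\,n^{-4}+O(n^{-31}),
\]
and \eqref{eq:ratios} finishes the proof.
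\end{proof}

\begin{corollary}[Alternation]\label{cor:alternation}
For $n<N$ we have $z_n=(1+o(1))(\beta_n-s_n)$ in $J_n$, which improves \eqref{B4}.
\end{corollary}

\begin{proof}
If $n$ is hit, this is Lemma~\ref{lem:flight}. Otherwise $n+1$ is hit, and Proposition~\ref{prop:recoil} applies to it. The term containing $\bar\kappa_{n+1}$ in \eqref{eq:flight} is then
\[
 -\tfrac12e^{\ii\pi/4}\,(3\sqrt2\,\pi\ii+o(1))\,n^4=(1+o(1))\beta_n.
\]
The term $\ii n$ and the error are $o(|\beta_n|+|s_n|)$.
\end{proof}

\section{Completion of the construction}\label{sec:completion}

\subsection{The finite evolutions}

\begin{proposition}[Parity of the cutoff]\label{prop:finite}
There is $n_0$ such that, for every $N\ge n_0$, the bootstrap regime holds on $[0,1]$ and, for $n_0\le n\le N$,
\begin{equation}\label{eq:parity}
 |\kappa_n|\ge n^{-13}\quad\text{if $N-n$ is odd},\qquad
 |\kappa_n|\le n^{-14}\quad\text{if $N-n$ is even}.
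\end{equation}
\end{proposition}

\begin{proof}
For fixed $N$, the regime consists of finitely many closed conditions on quantities that are continuous in time. They are strict at $t=0$. Suppose they hold on $[0,T]$. Then Propositions~\ref{prop:free} and~\ref{prop:patch} and Corollary~\ref{cor:alternation} make them strict on $[0,T]$, provided $n_0$ exceeds an absolute constant. So they hold on $[0,1]$. Now \eqref{eq:parity} follows from Proposition~\ref{prop:recoil} and \eqref{eq:wsmall}.
\end{proof}

We fix this $n_0$ and return to the original coordinates. The numbers $\kappa_n$ depend only on $b_n^+-b_n^-$, so they are not affected.

\subsection{Compactness with exact transport}

We use the following result of DiPerna and Lions \cite[Secs.~II and III]{DL}. Let $u$ be bounded and divergence free on $[0,1]\times\R^2$, with $\nabla u\in L^\infty_tL^4_x$. Then $u$ has a regular Lagrangian flow $\Phi$, and each $\Phi_t$ is measure preserving and invertible almost everywhere. For $f_0\in L^4$, the function $f_0\circ\Phi_t^{-1}$ is the only weakly continuous solution in $L^\infty_tL^4_x$ of $\partial_tf+\Div(uf)=0$ with $f(0)=f_0$, and it is renormalized.

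\begin{proposition}[Limits of the truncations]\label{prop:limit}
Every infinite set of cutoffs contains a sequence along which $\omega^N$ converges in $C([0,1];L^4_{\rm weak})$. The limit is part of a triple $(\omega,u,\Phi)$ that has all the properties asserted in Theorem~\ref{thm:main} for a single evolution. Along this sequence, each $\mu_n^\pm(t)$ converges weakly to $\mu_n^\pm(0)\circ\Phi_t^{-1}$, and its centroid converges.
\end{proposition}

\begin{proof}
We have $\|\omega^N(t)\|_p\le\|\omega_0\|_p$ and $\|K*f\|_\infty\lesssim\|f\|_1+\|f\|_4$. So the velocities $u^N$ are uniformly bounded, and all supports stay in one ball $B$. The transport equation bounds $\partial_t\omega^N$ in $L^\infty_tW^{-1,4}_x$, and likewise $\partial_t\mu_n^\pm$ for each fixed $n$. By the Arzel\`a--Ascoli theorem and a diagonal argument, $\omega^N$ and all the $\mu_n^\pm$ converge in $C([0,1];L^4_{\rm weak})$ along a subsequence. The centroids converge because the supports lie in $B$. Let $\omega$ be the limit of $\omega^N$; then $\omega(0)=\omega_0$.

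For $f\in L^4(B)$ we have $\|\nabla K*f\|_4\lesssim\|f\|_4$ and uniform decay of $K*f$ at infinity. Hence $f\mapsto K*f$ is compact from $L^4(B)$ to $C_0(\R^2)$. It follows that $u^N\to u=K*\omega$ in $C([0,1];L^\infty)$, and $\nabla u\in L^\infty_tL^4_x$. The momentum equation passes to the limit against divergence-free test fields, which gives \eqref{eq:momentum} with some pressure.

The transport equations pass to the limit as well. By the result quoted above, $\omega$ is renormalized, $\omega(t)=\omega_0\circ\Phi_t^{-1}$ for every $t$, and the limit of $\mu_n^\pm(t)$ is $\mu_n^\pm(0)\circ\Phi_t^{-1}$. Since $\Phi_t$ preserves measure, all norms and Casimirs are conserved. For $1<p<\infty$, the map $t\mapsto\omega(t)$ is weakly continuous in $L^p$ and has constant norm, so it is strongly continuous. Continuity in $L^1$ follows from $\supp\omega(t)\subset B$.
\end{proof}

\subsection{Completion of the theorem}

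Apply Proposition~\ref{prop:limit} to the even cutoffs and to the odd cutoffs. This gives two evolutions $(\omega^j,u^j,\Phi^j)$ from $\omega_0$. Put $t_*=\frac32t_{n_0}$.

The datum takes the values $\pm3^{11n_0}/\pi$ only on the two disks of index $n_0$. The images of these disks under $\Phi^j_{t_*}$ are therefore the sets $\{\omega^j(t_*)=\pm3^{11n_0}/\pi\}$, up to null sets. The difference of their centroids is $2\ii e_{n_0}d_{n_0}(1+\kappa^j)$, where $\kappa^j$ is the limit of $\kappa_{n_0}$ along the chosen sequence. By \eqref{eq:parity}, $\kappa^{\rm even}\ne\kappa^{\rm odd}$.

Hence $\omega^{\rm even}(t_*)\ne\omega^{\rm odd}(t_*)$, and some real $\varphi_*\in C_c^\infty(\R^2)$ has a positive pairing $\gamma_*$ with their difference. This is \eqref{eq:gap}, and Theorem~\ref{thm:main} follows once Lemma~\ref{lem:patch} is proved. The same argument at index $n$ shows that the two evolutions differ at each of the times $\frac32t_n$, $n\ge n_0$.

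\section{Proof of the patch estimate}\label{sec:patch}

\begin{proof}[Proof of Lemma~\ref{lem:patch}]
After a reflection we may take the sign $+$. Use the coordinate $y=x-b(t)$, in which $\mu$ has centroid zero. On $B(0,R)$ define $\Psi$ by $\nabla^\perp\Psi(t,y)=V(t,b+y)-V(t,b)$ and $\Psi(t,0)=0$. Taylor's formula gives
\[
 |\nabla^k\Psi|\lesssim\eps|y|^{2-k}\quad(k=0,1,2),\qquad|\partial_t\Psi|\lesssim\eps^2|y|^2.
\]
Since $b'=\int V\dd\mu$, particles move with velocity
\[
 \nabla^\perp(\psi+\Psi)+c,\qquad\psi=\log|\cdot|*\mu,\qquad c(t)=-\int\nabla^\perp\Psi\dd\mu.
\]
We will often use that $\eps R^2=\eps^{1/5}$ is small.

\subsubsection*{The variance}
Let $I(t)=\int|y|^2\dd\mu$, $I_*=\sup_{[0,T]}I$ and $L(t)=\iint\log|y-z|\dd\mu(y)\dd\mu(z)$. We may differentiate $L$ along the flow, since the velocity and the density are bounded on the support and $|y-z|^{-1}$ is locally integrable. This gives
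\[
 \frac{\mathrm d}{\mathrm dt}\Bigl(\frac L2+\int\Psi\dd\mu\Bigr)
 =\int\partial_t\Psi\dd\mu+c\cdot\int\nabla(\psi+\Psi)\dd\mu
 =\int\partial_t\Psi\dd\mu.
\]
Here we used that $\int\nabla\psi\dd\mu=0$ and that $c$ is perpendicular to $\int\nabla\Psi\dd\mu$. Therefore
\[
 L(t)-L(0)\lesssim(\eps+\eps^2T)I_*\lesssim\eps^{9/10}I_*.
\]

The Riesz rearrangement inequality \cite[Thm.~3.7]{LL} states that, for a nonnegative nonincreasing $k$, the integral $\iint k(|y-z|)f(y)f(z)\dd y\dd z$ does not decrease when $f\ge0$ is replaced by its symmetric decreasing rearrangement. The rearrangement of $\mu(t)$ is $\mu(0)$. The function $q(r)=\log r-r^2/(8R^2)$ increases on $(0,2R]$, and all distances in the support are at most $2R$. Take $k=q(2R)-q$ on $(0,2R]$, and $k=0$ beyond. Since $\iint|y-z|^2\dd\mu\dd\mu=2I$, we obtain
\[
 I(t)\le I(0)+4R^2\bigl(L(t)-L(0)\bigr)\le\tfrac12+C\eps^{1/10}I_*.
\]
For small $\eps$ we conclude that $I_*\le1$. In particular $\int|y|\dd\mu\le1$ and $|c|\lesssim\eps$.

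\subsubsection*{A high moment}
Put $\rho=|y|e^\Psi$, so that $\rho=(1+O(\eps^{1/5}))|y|$ and $|\nabla\rho|\lesssim1$. The field $K+\nabla^\perp\Psi=\nabla^\perp\log\rho$ is tangent to the level sets of $\rho$. Along a trajectory, away from $y=0$, we thus have
\begin{equation}\label{eq:rho}
 \rho'=\rho\,\partial_t\Psi+(K*\mu-K+c)\cdot\nabla\rho.
\end{equation}
The function $F=\rho^{60}$ is $C^2$ in $y$, and $|\nabla^kF|\lesssim|y|^{60-k}$ for $k\le2$. The moment $\mathcal M=\int F\dd\mu$ satisfies
\[
 \mathcal M'=\int(60F\,\partial_t\Psi+c\cdot\nabla F)\dd\mu
 +\iint\nabla F(y)\cdot\bigl(K(y-z)-K(y)\bigr)\dd\mu(y)\dd\mu(z).
\]
The first integrand is $O(|y|^{57})$, because $\eps^2R^5=1$ and $\eps R^2\le1$. For the second we use
\begin{equation}\label{eq:kernel}
 |K(y-z)-K(y)|=\frac{|z|}{|y||y-z|}.
\end{equation}
Where $|z|\le|y|/2$, the integrand is $O(|y|^{57}|z|)$. Where $|y|\le|z|/2$, it is $O(|y|^{58})=O(|z|^{57}|y|)$. The remaining region is symmetric in $y$ and $z$. There we may replace $\nabla F(y)\cdot K(y-z)$ by $\frac12(\nabla F(y)-\nabla F(z))\cdot K(y-z)$, and the integrand becomes $O(|y|^{58})=O(|y|^{57}|z|)$. Altogether,
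\[
 \mathcal M'\lesssim\int|y|^{57}\dd\mu\lesssim\mathcal M^{19/20},
 \qquad\text{so}\qquad\mathcal M\lesssim(1+T)^{20}\lesssim\eps^{-22}.
\]
By Chebyshev's inequality, the mass $m$ of $\mu$ outside $B(0,R/10)$ satisfies $m\lesssim\eps^{-22}R^{-60}=\eps^2$.

\subsubsection*{The support}
Let $R/5\le|y|\le R$. By \eqref{eq:kernel}, the part of $\mu$ inside $B(0,R/10)$ contributes $O(R^{-2})$ to $(K*\mu-K)(y)$. The rest has density at most $1/\pi$ and mass $m$, so it contributes $O(m^{1/2}+m/R)=O(\eps)$. At such points \eqref{eq:rho} gives
\[
 |\rho'|\lesssim\eps^2R^3+R^{-2}+\eps\lesssim\eps^{4/5}.
\]
Every particle of the support starts with $|y|\le1$. After the last time at which it has $|y|=R/5$, its value of $\rho$ changes by at most $C\eps^{4/5}T\le C\eps^{1/10}R$. Hence $|y|\le R/2$ throughout, if $\eps$ is small.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCK} E.~Bru\`e, M.~Colombo and A.~Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, preprint (2024).

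\bibitem{Choi} H.~Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.

\bibitem{CoI} M.~P.~Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Part I: A compactness criterion and the linear analysis}, arXiv:2610.30655.

\bibitem{CoII} M.~P.~Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Part II: The nonlinear construction}, arXiv:2611.10211.

\bibitem{Darwin} C.~Darwin, \emph{Note on hydrodynamics}, Proc. Cambridge Philos. Soc. \textbf{49} (1953), 342--354.

\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989), 511--547.

\bibitem{GP} F.~Grotto and U.~Pappalettera, \emph{Burst of point vortices and non-uniqueness of 2D Euler equations}, Arch. Ration. Mech. Anal. \textbf{245} (2022), 89--125.

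\bibitem{Hex} \emph{Non-unique vanishing-viscosity solutions of 2D Euler with vorticity in $L^p$}, Hexagon manuscript (2026), as described in \cite{HQSZ,HQSZ2}.

\bibitem{HQSZ} T.~Y.~Hou, X.~Qin, P.~Song and W.~Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{HQSZ2} T.~Y.~Hou, X.~Qin, P.~Song and W.~Zhang, \emph{A sharp uniqueness--nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations}, arXiv:2610.40552.

\bibitem{ISG} D.~Iftimie, T.~C.~Sideris and P.~Gamblin, \emph{On the evolution of compactly supported planar vorticity}, Comm. Partial Differential Equations \textbf{24} (1999), 1709--1730.

\bibitem{Lanford} O.~E.~Lanford III, \emph{Time evolution of large classical systems}, in Dynamical Systems, Theory and Applications, Lecture Notes in Physics \textbf{38}, Springer, 1975, 1--111.

\bibitem{LL} E.~H.~Lieb and M.~Loss, \emph{Analysis}, 2nd ed., Amer. Math. Soc., 2001.

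\bibitem{MB} A.~J.~Majda and A.~L.~Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge Univ. Press, 2002.

\bibitem{MP} C.~Marchioro and M.~Pulvirenti, \emph{Vortices and localization in Euler flows}, Comm. Math. Phys. \textbf{154} (1993), 49--61.

\bibitem{Meyer} D.~Meyer, \emph{Long time confinement of multiple concentrated vortices}, arXiv:2506.01477.

\bibitem{PL} J.~P\'erez Laraudogoitia, \emph{A beautiful supertask}, Mind \textbf{105} (1996), 81--83.

\bibitem{Thomson} J.~F.~Thomson, \emph{Tasks and super-tasks}, Analysis \textbf{15} (1954), 1--13.

\bibitem{Vishik} M.~Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II}, arXiv:1805.09426 and arXiv:1805.09440.

\bibitem{Y63} V.~I.~Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. \textbf{3} (1963), 1032--1066.

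\end{thebibliography}

\end{document}
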